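\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbb{F}}

\title{Sublinear Distance Labeling Beyond Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A distance labeling scheme gives every node of an $n$-node graph a bit string, so that the distance between two nodes can be computed from their two strings. Alstrup, Dahlgaard, Knudsen and Porat [ESA 2016] showed that $o(n)$ bits per node suffice for graphs with $n^{1+o(1)}$ edges. Their tool was a $D$-preserving scheme, which has to be exact only for distances of at least $D$. We prove the following for every fixed $\eps>0$.

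\textbf{1.} Exact labels of $o(n)$ bits exist for all graphs with at most $n^{3/2-\eps}$ edges. Their size is $n/2^{\Omega((\log n)^{1/3})}$, and the graph may be directed and have polynomially bounded edge lengths. To our knowledge, no sublinear bound was known for $n^{1+c}$ edges for any constant $c>0$.

\textbf{2.} For $2\le r\le n^{1-\eps}$, all undirected unweighted graphs have labels of size $(n/r)/2^{\Omega((\log n)^{1/3})}$ with additive error $r$.

\textbf{3.} For $n^{1/3+\eps}\le D\le n/\log^2 n$, the optimal size of $D$-preserving labels in undirected unweighted graphs is $\Theta(\frac nD\log D)$. The previous lower bound was $\Omega(\frac nD)$.
\end{abstract}

\section{Introduction}

A \emph{labeling scheme}~\cite{KNR92} stores a graph in its nodes. Each node receives a bit string, called its \emph{label}, and a query about two nodes must be answered from their labels and nothing else. We consider distance queries, and we measure a scheme by the length of the longest label it assigns to any graph in a given family.

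\paragraph{Exact distances}
For general undirected unweighted graphs the optimal size is $\Theta(n)$. The lower bound is about $n/2$ bits~\cite{GPPR04}, and $\frac{\log 3}{2}n+o(n)$ bits suffice~\cite{AGHP16}. Gavoille et al.~\cite{GPPR04} proved a lower bound of $\Omega(\sqrt n)$ for bounded-degree graphs and left open whether having few edges allows shorter labels.

Alstrup, Dahlgaard, Knudsen and Porat~\cite{ADKP16} showed that it does. For graphs with $m$ edges they obtained labels of size $O(\frac nR\log^2R)$, where $R=\log n/(1+\log\frac{m+n}{n})$. Gawrychowski, Kosowski and Uzna\'nski~\cite{GKU16} reduced this to $O(\frac nR\log R)$. Both schemes store the ball of radius about $R$ around each node explicitly. They are sublinear only when $R\to\infty$, that is, when $m=n^{1+o(1)}$.

\paragraph{Approximate distances}
An \emph{$r$-additive} scheme may overestimate a distance by up to $r$. For undirected graphs and $r\ge2$, labels of size $O(n/r)$ were given in~\cite{AGHP16}, and a sublinear bound for $r=2$ in~\cite{GKU16}. The bound of~\cite{ADKP16} is $O(\frac nr\cdot\frac{\polylog(r\log n)}{\log n})$. It gains less than a factor $\log n$ over $n/r$, and it gains nothing when $r$ is polynomial in $n$.

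\paragraph{Distance preserving}
Bollob\'as, Coppersmith and Elkin~\cite{BCE05} introduced \emph{$D$-preserving} schemes. They proved an upper bound of $O(\frac nD\log^2n)$ and, for directed graphs, a lower bound of $\Omega(\frac nD\log D)$. Alstrup et al.~\cite{ADKP16} improved the upper bound to $O(\frac nD\log^2D)$, and they credit a further improvement to $O(\frac nD\log D)$ to~\cite{GKU16}. For undirected graphs their lower bound is $\Omega(\frac nD)$, which leaves a gap of $\log D$.

\subsection{Related work}
The schemes for sparse graphs above use \emph{hubs}: two labels share a node that lies on a shortest path. Kosowski, Uzna\'nski and Viennot~\cite{KUV19} proved that some sparse graphs need $n/2^{O(\sqrt{\log n})}$ hubs per node on average. They also reduced the Sum-Index communication problem to distance labeling, and Kopelowitz, Korin and Roditty~\cite{KKR26} recently extended this reduction to constant stretch.

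Our scheme for Theorem~\ref{thm:main} does not use common hubs. As in the protocols of Pudl\'ak, R\"odl and Sgall~\cite{PRS97} and Ambainis~\cite{Amb96}, one party sends linear combinations of data and the other sends what is needed to cancel the unwanted terms. We choose the combinations by the interpolation method of Alman and Williams~\cite{AW17} (see also~\cite{WH26}). We apply it to matrix transposition, a map whose rigidity was considered by Mittal and Raz~\cite{MR21}. We also use Valiant's two-phase routing~\cite{Val82}, and a pruning step in the spirit of Clarkson and Shor~\cite{CS89} and Larsen and Williams~\cite{LW17}.

\subsection{Our results}
Throughout, $\eps>0$ is a constant on which the hidden constants may depend.

\paragraph{Sparse graphs:}
Our main result replaces the hypothesis $m=n^{1+o(1)}$ of~\cite{ADKP16,GKU16} by $m\le n^{3/2-\eps}$.

\begin{theorem}\label{thm:main}
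Fix $\eps>0$ and an integer $a\ge0$. Directed or undirected graphs with $n$ nodes, at most $n^{3/2-\eps}$ edges and integer edge lengths in $[0,n^a]$ have an exact distance labeling scheme of size
\[
 n\big/2^{\Omega((\log n)^{1/3})}.
\]
\end{theorem}

In this range a ball of radius three may contain the whole graph, so storing balls cannot work.

\paragraph{Approximate labeling schemes:}
Theorem~\ref{thm:main} gives shorter additive labels for general graphs, also when the error is polynomial.

\begin{theorem}\label{thm:add}
For every integer $r$ with $2\le r\le n^{1-\eps}$, undirected unweighted graphs on $n$ nodes have an $r$-additive labeling scheme of size $(n/r)\big/2^{\Omega((\log n)^{1/3})}$.
\end{theorem}

\paragraph{$D$-preserving labeling schemes:}
We show that the logarithmic factor is necessary in undirected graphs once $D$ is polynomially larger than $n^{1/3}$.

\begin{theorem}\label{thm:lower}
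For every integer $D$ with $n^{1/3}\le D\le n/2$, a $D$-preserving scheme for undirected unweighted graphs on $n$ nodes has size
\[
 \Omega\!\left(\frac nD\cdot\frac{\log^2(D^3/n)}{\log n}\right).
\]
For $n^{1/3+\eps}\le D\le n/\log^2n$ the optimal size is $\Theta(\frac nD\log D)$.
\end{theorem}

The final version of~\cite{GKU16} states its exact bound only for sparse graphs. We therefore include a short proof of the matching upper bound, for which we claim no novelty.

\paragraph{What is not proved:}
One would like exact labels of size $n^{1-\Omega(1)}$, sublinear labels for $n^{2-\eps}$ edges, and the optimal $D$-preserving size for all $D$. We obtain none of these. The ends of Sections~\ref{sec:pres} and~\ref{sec:sparse} explain where our arguments stop.

\section{Preliminaries}
Logarithms are to base $2$, and $n$ is assumed to be sufficiently large. We write $\dist(u,v)$ for the distance from $u$ to $v$, which is $\infty$ if there is no path. Graphs have no loops or parallel edges. In upper bounds for directed graphs, an undirected edge is treated as two opposite edges.

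\paragraph{Labeling schemes}
A scheme consists of an encoder, which sees the graph and assigns the labels, and a decoder, which sees an ordered pair of labels. The decoder may know the parameters of the family, since storing them costs $O(\log n)$ bits. For the labels of $u$ and $v$, an \emph{exact} scheme outputs $\dist(u,v)$, and an \emph{$r$-additive} scheme outputs a value in $[\dist(u,v),\dist(u,v)+r]$. A \emph{$D$-preserving} scheme outputs an upper bound on $\dist(u,v)$ that is exact whenever $\dist(u,v)\ge D$.

We use randomness only to show that suitable labels exist. All our schemes are correct for all pairs of nodes.

\section{$D$-preserving distance labeling schemes}\label{sec:pres}
This section proves Theorem~\ref{thm:lower}. The input graphs are unweighted.

\subsection{Lower bound}
We want $k\approx n/D$ sources and $k$ sinks such that each of the $k^2$ distances between them can be set independently to one of many values. The construction combines the alternating product of Hesse~\cite{Hes03}, the quadratic weights of~\cite{KUV19}, and the idea of Abboud and Bodwin~\cite{AB17} of giving each path private edges inside its nodes. We place the terminals on a sublattice, so that every source--sink pair has its own path. A constant fraction of the pairs is needed here, because the gain is only logarithmic.

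\begin{lemma}\label{lem:core}
Let $k,s\ge1$ and $W\ge2$ be integers. There is a family of undirected graphs on a common set of at most $W^{16s}k^{3/2+1/s}$ nodes, including $k$ sources and $k$ sinks, in which the matrix of source--sink distances is finite and takes $(2W)^{k^2}$ different values.
\end{lemma}

\begin{proof}
We first build a weighted graph $G_0$. Put
\[
 M=\lceil k^{1/(2s)}\rceil,\qquad X=\{0,\dots,MW-1\}^s,\qquad A=WsM^2 .
\]
The graph has layers $V_0,\dots,V_{2W}$, each a copy of $X\times X$. For every $\delta\in\{-(M-1),\dots,M-1\}^s$, join $(x,y)\in V_i$ to $(x+\delta,y)\in V_{i+1}$ if $i$ is even, and to $(x,y+\delta)\in V_{i+1}$ if $i$ is odd, whenever that node exists. The edge has weight $A+\|\delta\|_2^2$. Each layer has $M^{2s}\ge k$ nodes whose coordinates are all divisible by $W$. Choose $k$ of them in $V_0$ as sources and $k$ in $V_{2W}$ as sinks.

For a source $(x,y)$ and a sink $(x',y')$, let $P$ be the path that alternates the steps $(x'-x)/W$ and $(y'-y)/W$. It stays in $X\times X$, and its weight satisfies
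\[
 w(P)<2WA+2WsM^2=(2W+2)A .
\]
Any other walk between the same nodes is heavier. If it has $2W$ edges, this follows from the strict convexity of $\|\cdot\|_2^2$. Otherwise it has at least $2W+2$ edges, each of weight at least $A$. We call the $k^2$ paths $P$ \emph{designated}. Two consecutive edges of a designated path determine both of its steps and one of its nodes, so they determine the path.

We now remove the weights. Keep every node $z$ of $G_0$. For each edge $e$ at $z$, add a \emph{port} $(z,e)$ adjacent to $z$. Replace each edge $e=zz'$ by a path with $4Ww(e)$ edges between $(z,e)$ and $(z',e)$.

A designated path $P$ has $2W-1$ inner nodes. At an inner node $z$ where $P$ uses the edges $e$ and $e'$, the \emph{shortcut} of $P$ is a possible edge between $(z,e)$ and $(z,e')$. Different designated paths have different shortcuts. For every $P$ choose $j_P\in\{0,\dots,2W-1\}$, and insert all but the first $j_P$ shortcuts of $P$.

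A simple path between the ends of $P$ in the new graph induces a walk in $G_0$. If this walk is not $P$, the path has length more than $4W(w(P)+1)$. If the walk is $P$, the best such path pays $1$ at each end, $1$ at each inner node with a shortcut, and $2$ at each other inner node. Its length is
\[
 4Ww(P)+2W+1+j_P\le4W(w(P)+1),
\]
so this is the distance. Hence the distance matrix determines all the numbers $j_P$.

Finally, $G_0$ has at most $3W(MW)^{2s}$ nodes and at most $2W(MW)^{2s}(2M)^s$ edges. Each edge has weight at most $2A$ and so contributes at most $9sW^2M^2$ new nodes. Since $M\le2k^{1/(2s)}$, the total number of nodes is at most
\[
 21s\,2^sW^{2s+3}M^{3s+2}\le(2^{11}W^5)^s\,k^{3/2+1/s}\le W^{16s}k^{3/2+1/s}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:lower}]
Let $y=\log(D^3/n)\le2\log n$. If $y^2<1000\log n$, the claim follows from the bound $\Omega(n/D)$ of~\cite[Theorem 4]{ADKP16}, which holds for all $1\le D\le n-1$. Otherwise put
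\[
 k=\left\lfloor\frac n{2D}\right\rfloor,\qquad
 s=\left\lceil\frac{4\log n}{y}\right\rceil\le\frac{6\log n}{y},\qquad
 W=\left\lfloor2^{y/(64s)}\right\rfloor .
\]
Then $k\ge n/(4D)$, $W\ge2$ and $\log(2W)\ge y^2/(384\log n)$. Moreover
\[
 k^{3/2}\le\tfrac12n2^{-y/2},\qquad k^{1/s}\le2^{y/4},\qquad W^{16s}\le2^{y/4},
\]
so the graphs of Lemma~\ref{lem:core} have at most $n/2$ nodes.

Attach a new path of length $D$ to every source. This uses $kD\le n/2$ nodes, and we pad with isolated nodes to reach $n$. The far ends of the new paths are at distance at least $D$ from the sinks. The labels of these $2k$ nodes therefore determine the distance matrix. If labels have at most $L$ bits, then $2^{2k(L+1)}\ge(2W)^{k^2}$, and so
\[
 L\ge\frac k2\log(2W)-1=\Omega\!\left(\frac nD\cdot\frac{y^2}{\log n}\right).\qedhere
\]
\end{proof}

\subsection{The matching upper bound}
We choose hubs by random ranks, following Kosowski and Viennot~\cite{KV17}. The graph may be directed.

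\begin{lemma}\label{lem:medium}
For every integer $\ell\ge2$ there are labels of size $O((n/\ell+\log n)\log\ell)$ that give an upper bound on every distance and are exact for distances in $[7\ell,8\ell]$.
\end{lemma}

\begin{proof}
Make shortest paths unique by breaking ties as if the $i$th edge had length $1+2^{-i}$. Give each node $x$ an independent uniform rank $\pi(x)\in[0,1]$.

For a node $u$, choose an integer $b_u\in[5\ell,6\ell)$ such that at most $n/\ell$ nodes are at distance exactly $b_u$ from $u$. The shortest paths from $u$ to these nodes form a tree $T_u$. A \emph{window} is a downward path in $T_u$ that starts at depth at most $3\ell$ and ends at a leaf. The \emph{out-hubs} of $u$ are the nodes that have minimum rank in some window. Define $b'_u$ and the \emph{in-hubs} in the same way in the reversed graph.

A label lists the hubs of both kinds with their distances. The decoder minimizes $\dist(u,x)+\dist(x,v)$ over the out-hubs $x$ of $u$ that are in-hubs of $v$, and returns $\infty$ if there are none. Suppose $\dist(u,v)\in[7\ell,8\ell]$. The part of the shortest path from position $\dist(u,v)-b'_v$ to position $b_u$ is a window for both $u$ and $v$. Its node of minimum rank is a common hub, so the answer is exact.

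It remains to count hubs. Let $T_u$ have $k\le n/\ell$ leaves. A hub at depth at least $3\ell$ is the minimum of the path from depth $3\ell$ to some leaf, so there are at most $k$ such hubs. With probability at least $1/2$, at most $2n/\ell$ nodes of the graph have rank below $1/\ell$. We now bound the remaining hubs.

For $x\in T_u$, let $m(x)$ be the maximum, over the paths from $x$ down to a leaf, of the minimum rank on the path. Let $m^-(x)$ be the maximum of $m$ over the children of $x$, so that $m(x)=\min\{\pi(x),m^-(x)\}$. Each remaining hub $x$ has depth less than $3\ell$ and satisfies $1/\ell\le\pi(x)<m^-(x)$. Let $Z(x)$ be the number of nodes with these two properties in the subtree of $x$, and let $k(x)$ be the number of leaves in that subtree. Put $\psi(z)=\max\{1,\ell z\}$. We claim that for $x$ at depth at most $3\ell$,
\begin{equation}\label{eq:mgf}
 \E\big[2^{Z(x)}\psi(m(x))\big]\le2^{k(x)}.
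\end{equation}
At depth $3\ell$ we have $Z(x)=0$. Each path from $x$ to a leaf has at least $2\ell$ nodes, so $\E[\ell m(x)]\le k(x)$, and the left side is at most $1+k(x)$.

At smaller depths, fix the ranks below $x$ and average over $\pi(x)$, using the identity
\[
 \int_0^1 2^{\mathbf 1[1/\ell\le z<m^-]}\,\psi(\min\{z,m^-\})\,dz=\psi(m^-).
\]
The value $\psi(m^-(x))$ is at most the product of $\psi(m(c))$ over the children $c$. Their subtrees are independent, so \eqref{eq:mgf} follows by induction.

By Markov's inequality, $Z(u)>k+\log(8n)$ has probability at most $1/(8n)$. There are $2n$ trees, so for some choice of ranks every node has at most $h=O(n/\ell+\log n)$ hubs, where we take $h\ge n/\ell$. Such a set and its distances can be stored in $O(h\log\ell)$ bits.
\end{proof}

For $D\ge98$, apply the lemma with $\ell_0=\lfloor D/7\rfloor$ and $\ell_{i+1}=\lfloor8\ell_i/7\rfloor$ until all distances up to $n$ are covered, and return the smallest answer. The $\ell_i$ grow geometrically, so the total size is $O(\frac nD\log D+\log^3n)$. This is $O(\frac nD\log D)$ for $n^{1/3}\le D\le n/\log^2n$, which completes the proof of Theorem~\ref{thm:lower}.

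The exponent $1/3$ is the limit of our counting argument. Any $k$ terminals in an undirected graph have a subgraph with $O(n\sqrt k)$ edges that preserves their distances up to an additive $2$~\cite{CGK13}. Their distance matrix is thus described by $O(n\sqrt k\log n+k^2)$ bits. This is $O(k^2)$ when $k=\Theta(n/D)$ and $D\le n^{1/3}/\log n$.

\section{Graphs with $n^{3/2-\eps}$ edges}\label{sec:sparse}
We now prove Theorem~\ref{thm:main}, assuming without loss of generality that $\eps\le1/2$. The proof has two parts.
\begin{enumerate}
\item We give a parallel algorithm that computes all distances from a source $u$ in few rounds, helped by a short hint that depends on $u$. Its communication is $n^{1+o(1)}$ per round, although the graph has many more edges.
\item We show that, with some further advice, the output of one processor can be recovered from the initial memories of only $O(n^\eps)$ processors, which do not depend on $u$.
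\end{enumerate}
The label of $u$ will supply the hint and the advice. The label of $v$ will supply the memories.

\begin{definition}
An \emph{$(R,\Lambda)$-protocol} is a deterministic algorithm run by $n$ processors, one for each node. Each processor starts with its name, a private \emph{memory}, and a \emph{hint} that is common to all. There are $R$ rounds. In each round a processor sends at most $\Lambda$ messages of $O(\log n)$ bits to processors of its choice, and it receives at most $\Lambda$ messages. These bounds need only hold for the memories and hints that we use.
\end{definition}

\subsection{Pruning by sampling}
Fix a source $u$. Put $U=n^{a+1}$, which exceeds every finite distance, and let $d(y)=\min\{\dist(u,y),U\}$.

A \emph{link} from $x$ to $y\ne x$ is a triple $(x,y,\ell)$ with an integer $0\le\ell\le U$ and $d(y)\le d(x)+\ell$. It is \emph{tight} if $d(y)=d(x)+\ell$. Every edge, with its length, is a link.

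Let $E$ be a set of links with at most one link for each ordered pair. For node sets $S$ and $T$, define
\begin{align*}
 \mu(y)&=\min\big(\{U\}\cup\{d(x)+\ell:(x,y,\ell)\in E,\ x\in S\}\big),\\
 \lambda(x)&=\max\big(\{0\}\cup\{\mu(y)-\ell:(x,y,\ell)\in E,\ y\in T\}\big).
\end{align*}
Given a further set $H$, we say that $(x,y,\ell)\in E$ \emph{survives} if $x,y\notin H$ and $\lambda(x)+\ell<\mu(y)$. The value $\mu(y)$ is an upper bound on $d(y)$. The next lemma makes $\lambda$ a lower bound on $d$ outside $H$, and it leaves few survivors however large $E$ is.

\begin{lemma}\label{lem:prune}
For every $K\ge2$ there are sets $S\subseteq H$ and $T$ with $|H|+|T|\le5n/K$ such that
\begin{enumerate}
\item $\lambda(x)\le d(x)$ for all $x\notin H$, and
\item at most $K^3$ surviving links enter any node, and at most $K^3$ leave it.
\end{enumerate}
Both properties remain true if $H$ is enlarged.
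\end{lemma}

\begin{proof}
Put each node in $S$ with probability $1/K$ and in $T$ with probability $1/K^2$, all independently.

Call a link $(x,y,\ell)$ \emph{improving} if $d(x)+\ell<\mu(y)$. Sort the links entering $y$ by increasing $d(x)+\ell$. The improving ones precede the first link that starts in $S$, so their expected number is at most $K$. If $\lambda(x)>d(x)$, then $x$ has an improving link into $T$. Being improving does not depend on $T$. Hence the expected number of such nodes $x$ is at most $nK/K^2=n/K$.

Call a link \emph{open} if $\lambda(x)+\ell<\mu(y)$. Fix $S$, and sort the links leaving $x$ by decreasing $\mu(y)-\ell$. The open ones precede the first link that ends in $T$, so their expected number is at most $K^2$. The expected total number of open links is thus at most $nK^2$. In expectation, at most $2n/K$ nodes have more than $K^3$ open links entering or more than $K^3$ leaving.

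Let $H$ consist of $S$, the nodes with $\lambda(x)>d(x)$, and the nodes with too many open links. Both properties hold, and $\E[|H|+|T|]\le5n/K$. Enlarging $H$ does not change $\mu$ or $\lambda$.
\end{proof}

The \emph{hint for $E$} lists $S$, $T$ and $H$, the values of $d$ on $H$, and the values of $\mu$ on $T$. Given this hint, $\mu(y)$ is determined by the links entering $y$, and $\lambda(x)$ by the links leaving $x$.

Every node $y$ will keep an estimate $e(y)\ge d(y)$, initially $U$. We say that $y$ is \emph{done} if $e(y)=d(y)$. To \emph{prune $E$} means the following. Every $y\in H$ sets $e(y)=d(y)$. Every other node $y$ lowers $e(y)$ to $d(x)+\ell$, if that is smaller, for each link $(x,y,\ell)\in E$ with $x\in H$. Then all links that do not survive are discarded.

\begin{lemma}\label{lem:tight}
If $(x,y,\ell)\in E$ is tight, then after pruning either $y$ is done or the link has survived.
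\end{lemma}

\begin{proof}
If $x\in H$ or $y\in H$, then $y$ is done. Otherwise, since $S\subseteq H$, we have $e(y)\le\mu(y)$ after pruning. If $y$ is not done, then
\[
 \lambda(x)+\ell\le d(x)+\ell=d(y)<e(y)\le\mu(y).\qedhere
\]
\end{proof}

\subsection{A protocol for distances}

\begin{lemma}\label{lem:protocol}
Let $2\le K=2^J\le n$. There is a $(2J,O(K^6))$-protocol with the following property. Every graph as in Theorem~\ref{thm:main} has memories of $O(K^2n^{1-2\eps}\log n)$ bits each such that, for every source $u$, some hint of $O(Jn\log n/K)$ bits makes each processor $v$ output $\dist(u,v)$.
\end{lemma}

\begin{proof}
Put $\Delta=Kn^{1/2-\eps}$. Call a node \emph{low} if it has at most $\Delta$ incident edges, counting both directions. Only $O(n/K)$ nodes are not low. The memory of a low node lists its incident edges and the incident edges of each of its low neighbors, with their lengths. This takes $O(\Delta^2\log n)$ bits. The other memories are empty. Nothing here depends on the source.

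Now fix $u$ and a shortest path tree on the nodes reachable from $u$. Some residue class of depths modulo $K$ contains at most $n/K$ nodes. Let $H_0$ consist of these nodes and $u$. For $y$ in the tree, let $\rho(y)$ be the number of steps from $y$ up to its nearest ancestor in $H_0$, with $\rho(y)=0$ for $y\in H_0$. Then $\rho(y)<K$. Nodes outside the tree are done from the start.

The protocol has stages $0,\dots,J$. Each stage prunes one set of links, and the hint is the concatenation of the hints for these $J+1$ sets. Let $E_j$ be the set of survivors of stage $j$. We maintain the following invariant after stage $j$.
\begin{enumerate}
\item[(a)] Each link of $E_j$ is known to both its ends. At most $K^3$ of these links enter any node, and at most $K^3$ leave it.
\item[(b)] If $y$ is not done, then $\rho(y)>2^j$, and $E_j$ contains a tight link to $y$ from its $2^j$th ancestor.
\end{enumerate}

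\emph{Stage $0$.} We prune the set of all edges, after adding to $H$ the set $H_0$ and all nodes that are not low. Still $|H|=O(n/K)$.

This stage needs no communication. A node in $H$ reads its distance from the hint and has no surviving links. A node outside $H$ is low, and so are its neighbors outside $H$. From its memory and the hint it computes $\mu$ and $\lambda$ for itself and for these neighbors. It can therefore update its estimate and find all surviving links at itself, which gives (a).

If $y$ is not done, then neither $y$ nor its parent is in $H_0$, so $\rho(y)>1$. The tree edge into $y$ is tight and survives by Lemma~\ref{lem:tight}. This gives (b).

\emph{Stage $j+1$.} In the first round every node $h$ sends two kinds of messages.
\begin{itemize}
\item For each $(h,y,\ell')\in E_j$, it sends $e(h)+\ell'$ to $y$. The node $y$ lowers its estimate to this value if it is smaller.
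\item For each pair $(x,h,\ell),(h,y,\ell')\in E_j$ with $x\ne y$ and $\ell+\ell'\le U$, it sends the link $(x,y,\ell+\ell')$ to both $x$ and $y$.
\end{itemize}
Let $E$ consist of the shortest of these new links for each ordered pair. Both ends know each link of $E$, and at most $K^6$ links of $E$ enter or leave a node in each direction. Using the hint for $E$, every node computes its own values $\mu$ and $\lambda$. In the second round it sends them to the other ends of its links. The nodes can now prune $E$, which gives (a). In both rounds each node sends and receives $O(K^6)$ messages.

Suppose that $y$ is not done after this stage. Then it was not done after stage $j$, so $\rho(y)>2^j$ and $E_j$ has a tight link to $y$ from its $2^j$th ancestor $h$. The node $h$ was not done after stage $j$ either, since otherwise its message would have made $y$ done. Hence $\rho(h)>2^j$, and $E_j$ has a tight link to $h$ from the $2^j$th ancestor $x$ of $h$. It follows that $\rho(y)=\rho(h)+2^j>2^{j+1}$.

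The composed link from $x$ to $y$ is tight, so its length is $d(y)-d(x)\le U$. No link from $x$ to $y$ is shorter, so it belongs to $E$. It survives by Lemma~\ref{lem:tight}, which gives (b).

After stage $J$, a node that is not done would have $\rho(y)>K$. So all nodes are done, and each outputs its estimate, reading $U$ as $\infty$.
\end{proof}

\subsection{Simulating one processor}
The addresses used by the protocol depend on the source. A processor may therefore depend on different memories for different sources, while a label must fix its memories in advance. We first handle a single regular communication pattern, in which the rows of an array are senders and the columns are receivers.

\begin{lemma}\label{lem:transpose}
Let $k\ge2$ and $t\ge1$ be integers and let $Q=\{0,1\}^k$. Every array $(z_{x,y})_{x,y\in Q}$ of $B$-bit strings has an advice string of $O(4^ke^{-2t^2/k}B\log k)$ bits with the following property. For each $y$, column $y$ of the array is determined by the advice and the rows whose index is within Hamming distance $2t$ of $y$.
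\end{lemma}

\begin{proof}
Treat the $B$ bit positions separately. Let $\F$ be a prime field with $k<|\F|\le2k$, and view $z$ as a vector in $\F^{Q\times Q}$. Let $\sigma_i$ be the linear map that exchanges the $i$th bits of the two indices. These maps commute, and $\sigma=\sigma_1\cdots\sigma_k$ is transposition. Put $N=\sum_i(I-\sigma_i)/2$.

The space $\F^{Q\times Q}$ is a tensor product of $k$ spaces of dimension $4$. The map $\sigma_i$ acts on the $i$th factor, where it has eigenvalue $1$ three times and eigenvalue $-1$ once. So there is a common eigenbasis in which, for each $j$, exactly $\binom kj3^{k-j}$ vectors have $j$ of their $k$ eigenvalues equal to $-1$. On such a vector, $N$ acts as $j$ and $\sigma$ acts as $(-1)^j$.

Choose a polynomial $f$ over $\F$ of degree at most $2t$ with $f(j)=(-1)^j$ for all $j\in\{0,\dots,k\}$ such that $|j-k/4|\le t$. By Hoeffding's inequality, the map $L=\sigma-f(N)$ has rank at most
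\[
 \sum_{|j-k/4|>t}\binom kj3^{k-j}\le2\cdot4^ke^{-2t^2/k}.
\]
The advice consists of the coordinates of $Lz$ in a fixed basis of the image of $L$.

For all $x$ and $y$ we have
\[
 z_{x,y}=(\sigma z)_{y,x}=(Lz)_{y,x}+(f(N)z)_{y,x}.
\]
The first term is known from the advice. The map $f(N)$ is a linear combination of products of at most $2t$ of the $\sigma_i$. Hence the second term involves only rows within distance $2t$ of $y$.
\end{proof}

\begin{lemma}\label{lem:simulate}
For every constant $\gamma\in(0,1]$ there is a constant $c\in(0,1]$ such that the following holds whenever $R\ge1$, $1\le\Lambda\le n$, $Y\ge2$ and $R^2\log Y\le c\log n$. There are sets $\Gamma(v)$ of $O(n^\gamma)$ nodes, depending only on these parameters, such that every run of an $(R,\Lambda)$-protocol has an advice string of
\[
 O(Rn\Lambda\log^3n/Y)
\]
bits from which, given also the hint and the memories of the nodes in $\Gamma(v)$, the output of any processor $v$ can be computed.
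\end{lemma}

\begin{proof}
Put $g=\lceil2/\gamma\rceil$, $k=\lceil\log n/(g+1)\rceil$, $Q=\{0,1\}^k$ and $q=2^k$. Then $n\le q^{g+1}=O(n)$ and $q=O(n^{\gamma/2})$. Write node names as strings of $g+1$ digits from $Q$. The at most $q$ processors that share their first $g$ digits form a \emph{machine}, whose address is that string in $Q^g$.

In an \emph{exchange along digit $i$}, every machine sends a packet of $B$ bits to each of the $q$ machines, itself included, that agree with it in all other digits.

\emph{Routing.} We implement each round by $2g$ exchanges with $B=O(\Lambda\log^2n)$. Identify the messages of the round by sender and serial number. Assign them intermediate machines by a uniform $j$-wise independent hash function, where $j=\lceil3\log n\rceil$. A random polynomial of degree less than $j$ over a binary field of size $n^{O(1)}$ gives such a function, described by $O(\log^2n)$ bits.

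The first $g$ exchanges move each message to its intermediate machine by correcting digits $1,\dots,g$ in order. The next $g$ move it to its destination in the same way. Each message carries its identifier and destination.

Consider a packet in the $i$th exchange of the first half. A message can use it only if the last $g-i+1$ digits of its sending machine have given values. There are at most $q^{i-1}\cdot q\Lambda$ such messages, and each uses the packet with probability $q^{-i}$. In the second half the first $i$ digits of the destination are given. There are at most $q^{g-i}\cdot q\Lambda$ such messages, and each uses the packet with probability $q^{-(g-i+1)}$. In both cases the number $Z$ of messages in the packet has mean at most $\Lambda$. By $j$-wise independence, $\E\binom Zj\le\Lambda^j/j!$, and so
\[
 \Pr[Z\ge2\Lambda+j]\le\frac{\Lambda^j/j!}{\binom{2\Lambda+j}{j}}\le2^{-j}.
\]
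The round has $O(n)$ packets. Thus for some hash function every packet contains fewer than $2\Lambda+j$ messages and can be padded to exactly $B$ bits. We put one such function for each round in the advice.

\emph{Decoding.} An exchange consists of $q^{g-1}$ arrays of packets, with rows indexed by the sender's $i$th digit and columns by the receiver's. Apply Lemma~\ref{lem:transpose} to all these arrays with $t=\lceil\sqrt{k\log Y}\rceil$. This adds
\[
 O(q^{g+1}B\log k/Y)=O(n\Lambda\log^3n/Y)
\]
bits of advice per exchange. Since $Y\le n$, the hash functions are absorbed in this bound.

Regard machine addresses as strings of $gk$ bits. Given the advice and the hint, the state of a machine after an exchange is determined by the states, before the exchange, of the machines within Hamming distance $2t$. By induction, its final state is determined by the initial states of the machines within distance
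\[
 2gR\cdot2t\le8gR\sqrt{k\log Y}\le8g\sqrt{ck\log n}\le\alpha gk,
 \qquad\text{where }\alpha=8\sqrt{c(g+1)}.
\]
Choose $c$ so small that $\alpha\le1/2$ and the binary entropy of $\alpha$ is at most $\gamma/2$. A ball of this radius then contains at most $2^{\gamma gk/2}=O(n^{\gamma/2})$ machines. Let $\Gamma(v)$ be the set of processors in the ball around the machine of $v$. It has size $O(n^\gamma)$.
\end{proof}

\subsection{The labels}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c$ from Lemma~\ref{lem:simulate} with $\gamma=\eps$, and put
\[
 J=\big\lfloor(c\log n/28)^{1/3}\big\rfloor,\qquad K=2^J,\qquad Y=K^7 .
\]
The protocol of Lemma~\ref{lem:protocol} has $R=2J$ and $\Lambda=O(K^6)\le n$. Since $R^2\log Y=28J^3\le c\log n$, Lemma~\ref{lem:simulate} applies. The label of a node $v$ has two parts:
\begin{enumerate}
\item the hint and the advice for the run with source $v$;
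\item the name of $v$ and the memories of the nodes in $\Gamma(v)$.
\end{enumerate}
Neither $\Gamma(v)$ nor the memories depend on the source. From the first part of the label of $u$ and the second part of the label of $v$, the decoder therefore computes the output of processor $v$ in the run with source $u$. This output is $\dist(u,v)$.

The first part has $O(Jn\log^3n/K)$ bits. The second has $O(n^\eps\cdot K^2n^{1-2\eps}\log n)=n^{1-\eps+o(1)}$ bits. As $K=2^{\Theta((\log n)^{1/3})}$, the total is $n/2^{\Omega((\log n)^{1/3})}$.
\end{proof}

The exponent $3/2$ comes from stage $0$, where a node stores the edge lists of its neighbors. This needs the squared degree to be below $n$. The exponent $1/3$ comes from the $\Theta(\log K)$ rounds, each of which widens the Hamming ball by $\Theta(\sqrt{\log K\log n})$.

\section{Additive error}
As in~\cite{GKU16,ADKP16}, we handle dense regions with a dominating set. For large $r$ we replace the rest of the graph by a weighted graph on about $n/r$ nodes.

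\begin{proof}[Proof of Theorem~\ref{thm:add}]
Put $\tau=n^{\eps/4}$. Every label names the connected component of its node. Within a component of at most $r$ nodes the decoder answers $r$, so we may assume that all components are larger.

Suppose first that $r<8$. The nodes of degree at least $\tau$ have a dominating set $S$ of size $O(n\log n/\tau)$. Each node stores its distances to $S$. It also stores its label from Theorem~\ref{thm:main} for the graph obtained by deleting all edges at those nodes, which has at most $n\tau\le n^{5/4}$ edges. If a shortest path meets a node of degree at least $\tau$, the best route through $S$ has error at most $2$. Otherwise the second label gives the exact distance. The decoder returns the smaller value.

Now let $r\ge8$ and $s=\lfloor r/8\rfloor$. Call a node \emph{heavy} if its ball of radius $3s$ has at least $r\tau$ nodes, and \emph{light} otherwise. Choose a set $S$ of $O(n\log n/(r\tau))$ nodes that meets all such balls of heavy nodes. Fix a shortest path for every connected pair. Sample a set $X$ with probability $\min\{1,C\log n/s\}$ per node, for a large constant $C$. By Chernoff bounds and a union bound, we can choose $X$ so that
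\begin{itemize}
\item $|X|=O(n\log n/r)$;
\item $X$ meets every ball of radius $s$, and every $s$ consecutive nodes of a fixed path;
\item every light node has $O(\tau\log n)$ nodes of $X$ within distance $3s$.
\end{itemize}
Define a graph $G'$ on $X$ by joining two nodes if they are within distance $3s$ and at least one of them is light. The length of the edge is their distance. Pad $G'$ to $N=\Theta(n\log n/r)$ nodes, with $N\ge n^\eps$. It has $O(N\tau\log n)\le N^{4/3}$ edges, of length at most $N^{1/\eps}$, so Theorem~\ref{thm:main} applies to it.

For each node $u$, pick $u'\in X$ within distance $s$. The label of $u$ holds its distances to $S$, the value $\dist(u,u')$, and the label of $u'$ in $G'$. Its size is $(n/r)/2^{\Omega((\log n)^{1/3})}$.

\paragraph{Decoding}
The decoder returns the smaller of
\[
 \min_{z\in S}\big(\dist(u,z)+\dist(z,v)\big)
 \qquad\text{and}\qquad
 \dist(u,u')+\dist_{G'}(u',v')+\dist(v',v).
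\]
Both are upper bounds on $\dist(u,v)$. Let $P$ be the fixed path from $u$ to $v$. If $u'$ or some node of $P$ is heavy, then $P$ passes within distance $4s$ of $S$, and the first value has error at most $8s\le r$.

Otherwise list $u'$, the nodes of $X$ on $P$ in order, and $v'$. Consecutive nodes in this list are within distance $3s$. This also holds if $P$ misses $X$, because $P$ then has fewer than $s$ nodes. All nodes in the list except possibly $v'$ are light, so consecutive nodes are equal or adjacent in $G'$. Hence $\dist_{G'}(u',v')\le\dist(u,v)+2s$, and the second value has error at most $4s\le r$.
\end{proof}

\end{document}
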